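# Optimal unique continuation for the Anderson–Bernoulli model on $\mathbb Z^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a unique continuation theorem in every dimension $d\ge2$ for lattice Schrödinger operators with independent, bounded, non-degenerate random potentials, including Bernoulli potentials. Outside a single event of probability $e^{-cL}$, every solution in a cube of size $L$, at every energy, is at most exponentially smaller than its central value on a positive fraction of the cube. Nothing is assumed about the initial data or the growth of the solution. This solves a problem posed by Liu, Shi and Zhang. As consequences, we obtain in all dimensions a Liouville theorem for solutions bounded on a large portion of $\mathbb Z^d$, and unique continuation for the time-dependent equation from every set of density close to one.

## 1. Introduction

### 1.1. Background and related results

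Proofs of localization for the Anderson–Bernoulli model rest on lower bounds for solutions. An eigenvalue responds to the potential at a site only if the eigenfunction is not too small there. In $\mathbb R^d$, Bourgain and Kenig [BK05] obtained such bounds from quantitative unique continuation.

The corresponding statement on the lattice is false [Jit07]. For a constant potential, the function $(-1)^{x_1}\mathbf 1_{x_1=x_2}$ is a solution at one energy. For $d\ge3$ and suitable $z\in\mathbb C$,
$$u(x)=(-1)^{x_1}\mathbf 1_{x_1=x_2}\,z^{x_3}\tag{1.1}$$
is a solution at any prescribed energy. One therefore asks how many sites of a cube of size $L$ must carry values that are not much smaller than $|u(0)|$.

For arbitrary bounded potentials the answer can be as small as $L^{\lceil d/2\rceil}$ [Li26]. Lower bounds of this order, up to a logarithm and with super-exponentially small thresholds, were proved in [LZ22] for $d=3$ and in [LSZ26b] for all $d\ge3$.

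More is known in the plane. Buhovsky, Logunov, Malinnikova and Sodin [BLMS22] showed that a harmonic function bounded on a large portion of $\mathbb Z^2$ is constant. Building on their method, Ding and Smart [DS20] proved a probabilistic unique continuation theorem for Bernoulli potentials on $\mathbb Z^2$. Li [Li22] improved it to $cL^2$ sites at the threshold $e^{-CL\log L}$.

In general dimension, Liu, Shi and Zhang [LSZ26a, Theorem 2.6] obtained $cL^d$ sites at the threshold $e^{-CL}$, with probability at least $1-e^{-cL}$. Their result concerns one solution, whose energy and initial data are fixed before the potential is sampled. They asked [LSZ26a, Problem 2.7] whether **the same two bounds hold on an event that does not depend on the initial data.**

The closest result is due to Li, Liu and Zhang [LLZ26], who used it to prove localization near the spectral edge in all dimensions. They treat all solutions that satisfy the growth condition
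$$\|u\|_{\ell^\infty(Q_L)}\le e^{KL}|u(0)|.\tag{1.2}$$
For energies exponentially close to a fixed one, they obtain $cL^d/(\log L)^d$ sites at the threshold $e^{-CL}$, with failure probability $\exp(-c(L/\log L)^{1-1/d})$. Their appendix gives a version uniform in the energy for $d\ge3$. Without a growth condition, they report reaching $L^{3d/4}$ sites at a super-exponentially small threshold.

In this paper we solve the problem as posed, simultaneously for all complex energies. The main difficulty is the absence of (1.2): a solution may be arbitrarily large on the small set where it is not controlled. A Liouville theorem has to exclude exactly this behavior. We do not prove localization in any new regime.

### 1.2. Main results

Let $d\ge2$, let $\Delta u(x)=\sum_{|y-x|_1=1}u(y)$, and let $H=-\Delta+V$. We assume that the $V_x$, $x\in\mathbb Z^d$, are independent real random variables with
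$$|V_x|\le M,\qquad \operatorname{Var}V_x\ge\sigma^2>0.\tag{1.3}$$
They need not be identically distributed. Thus (1.3) covers the standard Anderson–Bernoulli model at every disorder, as well as the hierarchical model of [LSZ26a]. Write $Q_L=[-L,L]^d\cap\mathbb Z^d$. The constants $c,C>0$ below depend only on $d,M,\sigma$.

**Theorem 1.1 (Unique continuation).** *For every $L\ge C$, the following holds with probability at least $1-e^{-cL}$. For every $E\in\mathbb C$ and every $u:\mathbb Z^d\to\mathbb C$ with $Hu=Eu$ in $Q_L$,*
$$\#\Big\{x\in Q_L:\ |u(x)|\ge(2+|E|)^{-CL}\,\|u\|_{\ell^\infty(Q_{L/2})}\Big\}\ge cL^d .$$

**Remark 1.1.** The orders in Theorem 1.1 are optimal in the following sense.

- The threshold cannot be raised to $e^{-o(L)}$, because exponentially localized eigenfunctions exist [LLZ26].
- The fraction of sites cannot approach one. For every $V$, the solution equal to $\delta_0$ on $\{x_d=0\}$ and to $0$ on $\{x_d=-1\}$ is supported in $\{|x_1|+\dots+|x_{d-1}|\le|x_d|\}$.
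- For $d=2$ and Bernoulli potentials, the failure probability is at least $e^{-CL}$, since $V$ may be constant on the diagonal.

The threshold $e^{-CL}$ for all solutions is new also for $d=2$.

The lower and upper density of $S\subset\mathbb Z^d$ are the $\liminf$ and $\limsup$ of $\#(S\cap Q_L)/\#Q_L$.

**Theorem 1.2 (Liouville type theorems).** *Almost surely, the following hold for every $E\in\mathbb C$ and every nonzero $u$ with $Hu=Eu$ on $\mathbb Z^d$.*

1. *The set $\{x:|u(x)|\ge(2+|E|)^{-C|x|}\}$ has lower density at least $c$.*
2. *If $u$ is polynomially bounded outside a set of upper density $\eta\le c$, then $\operatorname{dist}(E,\operatorname{Spec}H)\le C\eta^{1/d}$.*

In particular, at an energy outside the spectrum, a solution bounded on a large enough portion of $\mathbb Z^d$ is zero. By (1.1), both assertions fail for constant potentials when $d\ge3$.

**Theorem 1.3 (The time-dependent equation).** *Almost surely, the following holds for every $Z\subset\mathbb Z^d$ whose complement has lower density less than $c$. Every $\delta_x$ is a finite linear combination of the vectors $H^k\delta_y$ with $k\ge0$ and $y\in Z$. Consequently, a solution of $i\partial_t\psi=H\psi$ on $(0,1)\times\mathbb Z^d$ that vanishes on $(0,1)\times Z$ vanishes identically.*

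The set $Z$ may depend on the potential, and $\psi$ may grow arbitrarily fast.

### 1.3. New ingredients of proof

We take two ideas from [LLZ26]. One is to choose, by the pigeonhole principle, a boundary that carries few large values. The other is to increase the number of large values by the Loomis–Whitney inequality. Propagation along diagonal lines comes from [BLMS22, DS20], and the cone property from [LZ22]. The new ingredients are the following.

- **No martingale is used.** In [LSZ26a, LLZ26] the potential is revealed step by step. In [LLZ26], uniformity in the initial data then comes from a volume count, which needs (1.2). We instead delete the equation on a set $I$ of free sites and reconstruct $u$ from both sides of $I$. The deleted equations express each $V_x$, $x\in I$, as a ratio of two linear forms in a few parameters, and these forms do not depend on $V|_I$. Counting sign patterns, as in Vapnik–Chervonenkis theory [VC71], shows that this is unlikely. The count does not depend on the size of the parameters, and the energy costs only a polynomial factor.

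- **Tilted coordinates in every dimension.** We use coordinates in which every axis is a diagonal of $\mathbb Z^d$ and the equation is triangular along each axis. The position of the free sites can then vary from one column to the next.

- **A surface bound and a descent through scales.** The first two ingredients give $cL^d$ sites at the threshold $e^{-CL^3}$. To reach $e^{-CL}$, we show that the interface between large and very small values has at most surface order. Summing this bound over scales shows that the large values fill macroscopic blocks with a fixed density.

### 1.4. Notations

- $|\cdot|$ is the $\ell^\infty$-norm on $\mathbb Z^d$, $\mathbf e_1,\dots,\mathbf e_d$ is the standard basis, and $\mathbf 1=(1,\dots,1)$.
- $\gamma=1-1/d$ and $\Gamma=\Gamma(E)=2d+M+|E|$.
- A *dyadic* number is one of $2,4,8,\dots$.
- $c$ and $C$ may change from line to line. Further dependence is shown by a subscript.
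- Events that quantify over solutions are projections of Borel sets or complements of such sets. They are measurable once the probability space is completed.

### 1.5. Structure of the paper

Section 2 contains the deterministic estimates. The central probabilistic estimate is proved in Section 3. Section 4 gives unique continuation with a rough threshold, and Section 5 gives the optimal threshold. The main theorems are deduced in Section 6. Some standard tools are collected in the Appendix.

## 2. The transversality analysis

### 2.1. Tilted coordinates

Define
$$(\Phi x)_j=\sum_{a\le j}x_a-\sum_{a>j}x_a,\qquad \mathbb L=(2\mathbb Z)^d\cup(2\mathbb Z+1)^d,\qquad \mathcal N=\{\pm\Phi\mathbf e_a:1\le a\le d\}.$$

**Lemma 2.1.** *The map $\Phi:\mathbb Z^d\to\mathbb L$ is a bijection, and $|x|\le|\Phi x|$. We have $\pm\mathbf 1\in\mathcal N\subset\{\pm1\}^d$. For every $i$, there are $v_i^+,v_i^-\in\mathcal N$ with $v_i^+-v_i^-=2\mathbf e_i$.*

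*Proof.* The $j$-th coordinate of $\Phi\mathbf e_a$ is $1$ for $j\ge a$ and $-1$ for $j<a$. Put $\mathbf e_{d+1}=-\mathbf e_1$, and take $v_i^+=\Phi\mathbf e_i$ and $v_i^-=\Phi\mathbf e_{i+1}$. The image of $\Phi$ is a subgroup of $\mathbb L$ containing $\mathbf 1$ and all $2\mathbf e_i$, so it equals $\mathbb L$. Finally, $2x_1=(\Phi x)_1+(\Phi x)_d$, and $2x_a=(\Phi x)_a-(\Phi x)_{a-1}$ for $a\ge2$. ∎

Until Section 6 we work on $\mathbb L$, where the equation reads
$$\sum_{w\in\mathcal N}u(x+w)=(V_x-E)u(x).\tag{2.1}$$
A *solution in $U$* is a pair $(E,u)$, with $E\in\mathbb C$ and $u:\mathbb L\to\mathbb C$, that satisfies (2.1) at every $x\in U$. For a solution we put
$$f(x)=\frac{\log|u(x)|}{\log\Gamma(E)},\qquad N(U,t)=\#\{x\in U:\ f(x)\ge t\}.$$
For integers $r$, let
$$\Lambda_r(x)=\mathbb L\cap\big(x+[-r,r)^d\big),\qquad \Lambda_r=\Lambda_r(0),\qquad \partial\Lambda_r=\Lambda_r\setminus\Lambda_{r-2}.$$
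Assumption (1.3) is invariant under translations, so the results stated at the origin hold at every center. Statements involving $f(0)$ are trivial when $u(0)=0$, and we ignore that case.

An *$i$-line* is a set $y+2\mathbb Z\mathbf e_i$ with $y\in\mathbb L$. Two consecutive sites $y,y'$ of an $i$-line have the form $x+v_i^\pm$ for a unique $x$, which we call their *center*. The equation at the center is
$$u(y)=-u(y')+(V_x-E)u(x)-\sum_{w\in\mathcal N\setminus\{v_i^\pm\}}u(x+w).\tag{2.2}$$
The moduli of the coefficients on the right sum to at most $\Gamma$.

Let $s_j\in\{\pm1\}$, $j\ne i$, be the common coordinates of $v_i^\pm$. Every site $z\ne y'$ on the right of (2.2) satisfies $|z-y|\le2$ and has $z_i$ between $y_i$ and $y'_i$. Moreover,
$$s_jz_j\le s_jy_j\ \text{ for all }j\ne i,\ \text{ with strict inequality for some }j.\tag{2.3}$$

### 2.2. Cone property

**Proposition 2.2 (Cone property).** *If (2.1) holds at $x+\mathbf 1$, then there is $y\ne x$ with $y-x\in\{0,1,2\}^d$ and $f(y)\ge f(x)-1$.*

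*Proof.* Solve the equation at $x+\mathbf 1$ for $u(x)$. The other sites have the stated form, and the moduli of their coefficients sum to at most $\Gamma$. ∎

We call the sequence obtained by iterating Proposition 2.2 the *chain* from $x$.

**Lemma 2.3.** *Let $K\ge C$. For every solution in $\Lambda_K$, some hyperplane $P=\{y_i=m\}$ satisfies*
$$N\big(P\cap\Lambda_K,\ f(0)-CK^2\big)\ge c\sqrt K .$$

*Proof.* Let $g=\lfloor\sqrt{K/(10d)}\rfloor$. Fix $t$, and call $y\in\Lambda_K$ *high* if $f(y)\ge t$. Suppose that every coordinate hyperplane contains fewer than $g$ high sites. It suffices to show that $f(0)\le t+CK^2$.

Fix $i$. The *lateral boundary* consists of the $y\in\Lambda_K$ with $y_j\notin[-K+2,K-2)$ for some $j\ne i$. It is covered by $4(d-1)$ hyperplanes, so it has fewer than $4dg$ high sites. The interval $[1,K)$ contains $4dg$ disjoint windows of $2g$ consecutive integers. For one of them, say $W_i$, the slab $S_i=\{y\in\Lambda_K:y_i\in W_i\}$ has no high site in the lateral boundary.

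An $i$-line that meets $S_i$ does so in $g$ sites. These lie in a common hyperplane, so one of them is not high. Suppose the line is outside the lateral boundary. By (2.3), the equations (2.2) for its consecutive sites in $S_i$ otherwise involve only sites of $S_i$ with a smaller value of $\sum_{j\ne i}s_jy_j$. If $X\ge\Gamma^t$ bounds $|u|$ at those sites, then $|u|\le g\Gamma X$ on this part of the line. The sum takes at most $2dK$ values, so induction gives
$$|u|\le(g\Gamma)^{2dK}\Gamma^t\le\Gamma^{t+CK^2}\quad\text{on }S_i .$$

The coordinates of the chain from $0$ are nondecreasing and have increments at most $2$. The chain therefore cannot jump over a window. It reaches one of $S_1,\dots,S_d$ within $dK$ steps, without leaving $\Lambda_K$. Hence $f(0)\le t+CK^2+dK$. ∎

## 3. The free sites estimate

### 3.1. Counting sign patterns

Let $V'_x$ be an independent copy of $V_x$. If an interval of length $\sigma$ has probability $p$, then
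$$2\sigma^2\le\mathbb E(V_x-V'_x)^2\le\sigma^2+4M^2(1-p^2).$$
Thus every interval of length $\sigma$ has probability at most $q:=(1-\sigma^2/4M^2)^{1/2}<1$. Put $\tau=8/\sigma$.

**Lemma 3.1.** *Let $D,n,W\ge1$ be integers, and let $I$ be a set of at most $W$ sites. For $x\in I$, let $a_x(E,\theta)$ and $b_x(E,\theta)$ be deterministic functions that are linear in $\theta\in\mathbb C^D$ and polynomial of degree at most $n$ in $E$. The probability that some $(E,\theta)$ satisfies*
$$|a_x-V_xb_x|\le1\ \text{ for all }x\in I,\qquad \#\{x\in I:|b_x|\ge3\tau\}\ge J\tag{3.1}$$
*is at most $(Wn)^2\exp\big(CD\log(2+W/D)\big)\,q^{J/2}$.*

*Proof.* Suppose that (3.1) holds. Replacing $\theta$ by $i\theta$ if necessary, we have $|\operatorname{Re}b_x|\ge2\tau$ at $J/2$ or more sites. From now on $a_x,b_x$ denote the real parts. They are real linear forms in $\theta\in\mathbb R^{2D}$, with coefficients polynomial in $(\operatorname{Re}E,\operatorname{Im}E)$. They still satisfy $|a_x-V_xb_x|\le1$.

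**(Step 1)** We replace $\theta$ by a member of a deterministic family of rational functions of $E$.

Let $\mathcal G=\frac\sigma4\mathbb Z\cap[-M-\sigma,M+\sigma]$, and choose $g_x\in\mathcal G$ with $|g_x-V_x|\le\sigma/8$. Keeping $E$ fixed, record the following inequalities, all of which $\theta$ satisfies.

- If $|b_x|<\tau$, record $\pm b_x\le\tau$.
- If $|b_x|\ge\tau$ and $b_x$ has sign $s$, record $sb_x\ge\tau$ and $\pm(a_x-g_xb_x)\le\frac\sigma4sb_x$.
- If moreover $|b_x|\ge2\tau$, also record $sb_x\ge2\tau$.

These inequalities belong to a deterministic list of length at most $CW$. They define a nonempty polyhedron in $\mathbb R^{2D}$.

By Lemma A.1(3), this polyhedron contains a point $\theta'$ obtained as follows. We turn $k\le2D$ of the inequalities into equations, set all but $k$ coordinates to zero, and solve the resulting nonsingular system. By Cramer's rule, $\theta'=P(E)/P_0(E)$ with $P_0(E)\ne0$. Here $P$ and $P_0$ are polynomials in $(\operatorname{Re}E,\operatorname{Im}E)$ of degree at most $2Dn$. They depend only on the chosen inequalities and coordinates. The number of choices is at most
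$$4^D\sum_{k\le2D}\binom{CW}{k}\le\exp\big(CD\log(2+W/D)\big).$$

Call $x$ *active* if $|b_x(E,\theta')|>\tau$. The recorded inequalities show that at least $J/2$ sites are active. They also show that every active site satisfies
$$\Big|\frac{a_x(E,\theta')}{b_x(E,\theta')}-V_x\Big|\le\frac{3\sigma}8.\tag{3.2}$$

**(Step 2)** Fix $P$ and $P_0$. Consider the signs at $E$ of
$$P_0,\qquad b_x(E,P)\pm\tau P_0,\qquad a_x(E,P)-g\,b_x(E,P)\qquad(x\in I,\ g\in\mathcal G).$$
These are at most $CW$ polynomials of degree at most $3Dn$ in two real variables. By Lemma A.1(2), they have at most $(CWDn)^2$ sign vectors.

A sign vector determines the active set. At each active site, it also places the ratio in (3.2) between two consecutive points of $\mathcal G$. It therefore confines $V_x$ to a deterministic interval of length $\sigma$ at each of at least $J/2$ deterministic sites. This has probability at most $q^{J/2}$, and a union bound finishes the proof. ∎

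### 3.2. Reconstruction from both sides

Fix a direction $i$ and a dyadic *width* $K$.

- A *$K$-block* is a set $\mathbb L\cap(Kz+[0,K)^d)$ with $z\in\mathbb Z^d$.
- A *column* is the union of all translates of a $K$-block by $K\mathbb Z\mathbf e_i$.
- The *slice of index $m$* in a column consists of its sites with $y_i\in\{2m,2m+1\}$.

A slice meets each $i$-line of its column exactly once and has at most $K^{d-1}$ sites. A $K$-block is the union of $K/2$ slices.

**Definition 3.1.** A *configuration* consists of finitely many slices, each called either *free* or *pinned*, such that between any two free slices of the same column there is a pinned slice. For $r\ge4$ we put
$$I=\Lambda_{r-2}\cap\bigcup_{\Sigma\text{ free}}\Sigma,\qquad T=\partial\Lambda_r\cup\Big(\Lambda_r\cap\bigcup_{\Sigma\text{ pinned}}(\Sigma+v_i^+)\Big).$$

**Lemma 3.2.** *There are an integer $n\le Cr(1+r/K)$ and functions $u_{E,\theta}:\Lambda_r\to\mathbb C$, for $E\in\mathbb C$ and $\theta\in\mathbb C^T$, with the following properties.*

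1. *$u_{E,\theta}$ is linear in $\theta$, is a polynomial of degree at most $n$ in $E$, and does not depend on $V|_I$.*
2. *$\|u_{E,\theta}\|_\infty\le\Gamma^n\|\theta\|_\infty$.*
3. *Every solution $(E,u)$ in $\Lambda_r$ satisfies $u=u_{E,u|_T}$ on $\Lambda_r$.*

*Proof.* For each column, choose a continuous piecewise linear function $h:\mathbb R\to\mathbb R$ with slopes $\pm1$, as follows. Its local maxima are exactly the points $m-\frac12$, where $m$ is the index of a free slice. Its local minima lie at indices of pinned slices. Definition 3.1 makes this possible.

To a site $y$ we attach the column and the slice index $m(y)$ of $y-v_i^+$. Set $u_{E,\theta}=\theta$ on $T$.

If $y\in\Lambda_r\setminus T$, then $m(y)$ is not a local extremum of $h$. So exactly one neighbor $y'$ of $y$ on its $i$-line has $h(m(y'))=h(m(y))-1$. The center of $y,y'$ lies in the attached column, in the slice of index $\max(m(y),m(y'))$. This slice is not free, because $h$ is monotone between $m(y)$ and $m(y')$. We define $u_{E,\theta}(y)$ by (2.2). All sites involved lie in $\Lambda_r$, because $y\notin\partial\Lambda_r$.

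It remains to bound the depth of this recursion. Consider a sequence of sites, each of which occurs in the formula for the previous one. Call a step *transversal* if it is not of the form $y\to y'$.

By (2.3), there are at most $2dr$ transversal steps. Also, each coordinate $j\ne i$ is monotone along the sequence. Hence the attached column changes at most $d(1+2r/K)$ times.

While the column stays the same, $h(m(\cdot))$ decreases by one at each step $y\to y'$. It increases by at most one at each transversal step, and it stays in an interval of length $r$. The sequence therefore has at most $n\le Cr(1+r/K)$ steps.

The recursion is thus well defined, and (1)–(3) follow by induction on the depth. ∎

### 3.3. The probabilistic estimate

**Proposition 3.3 (Free sites estimate).** *There are $c_1,C_1>0$ with the following property. Fix a configuration, $r\ge4$, $D,J>0$ and $W\ge\#T+\#I$. The probability that some solution in $\Lambda_r$ and some $t\in\mathbb R$ satisfy*
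$$N(T,t)\le D,\qquad N\big(I,\ t+C_1r(1+r/K)\big)\ge J$$
*is at most*
$$r^{C_1}\exp\big(C_1D\log(2+W/D)-c_1J\big).$$

*Proof.* We may take $W=\#T+\#I\le Cr^d$. Let $D'=\min(\lceil D\rceil,\#T)$, and let $n$ be as in Lemma 3.2.

Given such a solution, multiply it by a constant so that $t=-n-1$. Choose $T'\subset T$ with $\#T'=D'$ that contains all sites of $T$ where $f\ge t$. Put $\theta=u\mathbf 1_{T'}$. Lemma 3.2 gives
$$\|u-u_{E,\theta}\|_{\ell^\infty(\Lambda_r)}\le\Gamma^{-1}.$$
No upper bound on $\theta$ is used here.

For $x\in I$, set
$$b_x=u_{E,\theta}(x),\qquad a_x=Eu_{E,\theta}(x)+\sum_{w\in\mathcal N}u_{E,\theta}(x+w).$$
Since $u$ satisfies (2.1) at $x$, we have $|a_x-V_xb_x|\le1$ for every $x\in I$. If $C_1$ is large, then $|b_x|\ge3\tau$ at $J$ or more sites.

For fixed $T'$, condition on the potential outside $I$. By Lemma 3.2(1), $a_x$ and $b_x$ become deterministic functions of $(E,\theta)\in\mathbb C\times\mathbb C^{T'}$, so Lemma 3.1 applies. There are at most $(eW/D')^{D'}$ choices of $T'$. Finally, $Wn\le r^C$ and
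$$D'\log(2+W/D')\le D\log(2+W/D)+C\log r.$$
This gives the stated bound. ∎

## 4. Unique continuation with a rough threshold

### 4.1. Preliminary lemmas

**Lemma 4.1.** *Let $K\ge C$ be dyadic. With probability at least $1-e^{-c\sqrt K}$, every solution in $\Lambda_K$ satisfies*
$$N(\Lambda_K,\ f(0)-CK^2)\ge K^{4/3}.$$

*Proof.* Let $t=f(0)-CK^2$ with $C$ large, and suppose that $N(\Lambda_K,t)<K^{4/3}$. The shells $\partial\Lambda_r$ with even $r\in(K/2,K]$ are disjoint. So one of them has $N(\partial\Lambda_r,t)\le4K^{1/3}$.

Lemma 2.3, applied in $\Lambda_{K/2}$, gives a hyperplane $\{y_i=m\}$ that contains $c\sqrt K$ sites of $\Lambda_{K/2}$ with $f\ge t+2C_1K$. In each column of direction $i$ and width $K$ that meets $\Lambda_K$, declare the slice of index $\lfloor m/2\rfloor$ to be free. No slice is pinned.

For fixed $r,i,m$, Proposition 3.3 bounds the probability of this situation by $\exp(CK^{1/3}\log K-c\sqrt K)$. There are at most $CK^2$ choices of $r,i,m$. ∎

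**Lemma 4.2 (Growth lemma).** *There is $C_2$ with the following property. Let $K\le L$ be dyadic, let $\rho,\psi\in(0,1]$, and put $J=\rho\psi^\gamma L^{d-1}$. Assume*
$$\rho K^{d-1}\ge C_2\log(2K/\psi),\qquad J\ge C_2\log L.\tag{4.1}$$
*With probability at least $1-e^{-cJ}$, the following holds for every solution in $\Lambda_L$, every $t$ and every $r\le L$. If at least $\psi(2L/K)^d$ of the $K$-blocks $B\subset\Lambda_{r-2}$ satisfy $N(B,t)\ge\rho K^d$, then*
$$N\big(\partial\Lambda_r,\ t-2C_1L^2/K\big)\ge\frac{cJ}{\log(2+1/(\rho\psi))}.$$

*Proof.* Put $n=2L/K$. Call the blocks in the hypothesis *heavy*, and regard them as points of a grid of side $n$.

**(Step 1: choice of the free slices.)** Discard every heavy block that lies in a column, of any direction, with fewer than $\psi n/(2d)$ heavy blocks. At least $\psi n^d/2$ heavy blocks remain. By Lemma A.1(1), there is a direction in which at least $\psi^\gamma n^{d-1}/2$ columns each contain at least $\psi n/(2d)$ heavy blocks.

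Sample $k=\lceil2d/\psi\rceil$ of the $n$ block positions in this direction, independently and uniformly. Each of these columns has a heavy block at a sampled position with probability at least $1-1/e$. So for some sample, this happens in at least
$$p=\lceil\psi^\gamma n^{d-1}/4\rceil$$
columns.

Take $p$ such columns and one such block in each. In each of these blocks, take a slice $\Sigma$ with $N(\Sigma,t)\ge2\rho K^{d-1}$. Declare these slices free, and pin none. Then
$$T=\partial\Lambda_r,\qquad \#T+\#I\le CL^{d-1},\qquad N(I,t)\ge J':=2p\rho K^{d-1}\ge J.$$

**(Step 2: the number of choices.)** At most $\min(k,p)$ positions are used. Hence the number of configurations that can arise is at most
$$d\,n^{\min(k,p)}\binom{n^{d-1}}p(kK)^p .$$
If $\psi\le n^{-1/4}$, then $p\log n\le4p\log(1/\psi)$. Otherwise, $k\log n\le Cn^{3/4}\le Cp$. In both cases the number of configurations is at most $\exp(Cp\log(2K/\psi))$. By (4.1), this is at most $e^{c_1J'/4}$ when $C_2$ is large.

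**(Step 3: the union bound.)** Let $D=c'J/\log(2+1/(\rho\psi))$ and $W=CL^{d-1}$. For small $c'$,
$$C_1D\log(2+W/D)\le Cc'\big(1+\log(1/c')\big)J\le c_1J'/4.$$
Apply Proposition 3.3 at the level $t-2C_1L^2/K$, and sum over the configurations and over $r$. By (4.1), the powers of $L$ contribute at most $e^{c_1J'/4}$. The total probability is at most $e^{-c_1J'/4}$. ∎

### 4.2. A positive fraction of sites

**Proposition 4.3.** *There is $\varepsilon_0>0$, depending only on $d,M,\sigma$, with the following property. For every dyadic $L\ge C$, with probability at least $1-\exp(-L^{1/5})$, every solution in $\Lambda_L$ satisfies*
$$N(\Lambda_L,\ f(0)-L^3)\ge\varepsilon_0L^d .$$

*Proof.* Let $\alpha=1/(4d^2)$. We take $\varepsilon_0$ small and then $L$ large.

Fix $\varphi\in[L^{1-d},\varepsilon_0]$ and $r\le3L/4$. We claim that, outside an event of probability $\exp(-cL^{1/4})$, all solutions in $\Lambda_L$ and all $t$ satisfy
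$$N(\Lambda_r,t)\ge\varphi L^d\ \Longrightarrow\ N\big(\Lambda_{r+\lceil\varphi^\alpha L\rceil},\ t-CL^2\big)\ge\varphi^{1-1/(2d)}L^d.\tag{4.2}$$

Choose a dyadic $K\in[\varphi^{-\alpha},2\varphi^{-\alpha})$. Then $K^d\le CL^{1/4}$, and $K$ is much smaller than $\varphi^\alpha L$.

Call $x$ *bad* if the conclusion of Lemma 4.1 fails in $\Lambda_K(x)$. For small $\varepsilon_0$ we have $e^{-c\sqrt K}\le c\varphi^2$, so Lemma A.2 applies. Outside an event of probability $\exp(-cL^{3/4})$, at most $\varphi L^d/2$ sites of $\Lambda_L$ are bad.

If $N(\Lambda_r,t)\ge\varphi L^d$, then at least $\varphi L^d/2$ sites $x\in\Lambda_r$ have $f(x)\ge t$ and are not bad. For each of them, one of the at most $3^d$ $K$-blocks $B$ meeting $\Lambda_K(x)$ satisfies
$$N(B,t-CK^2)\ge3^{-d}K^{4/3}.$$
Each block arises from at most $(3K)^d$ sites $x$, and all these blocks lie in $\Lambda_{r+2K}$.

We apply Lemma 4.2 with $\rho=3^{-d}K^{4/3-d}$ and $\psi=c\varphi$. The first condition in (4.1) holds for small $\varepsilon_0$, because $K^{1/3}\ge\varphi^{-\alpha/3}$. The second holds because
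$$J\ge cK^{1-d}(\varphi L^d)^\gamma\ge cL^{1/4}.$$
There are at least $\varphi^\alpha L/3$ disjoint shells between $\Lambda_{r+2K}$ and the complement of $\Lambda_{r+\lceil\varphi^\alpha L\rceil}$. Summing over them, we find at least
$$\frac{c\,\varphi^{\gamma+d\alpha}}{\log(1/\varphi)}L^d=\frac{c\,\varphi^{1-3/(4d)}}{\log(1/\varphi)}L^d\ge\varphi^{1-1/(2d)}L^d$$
sites with $f\ge t-CL^2$. This proves (4.2).

By Lemma 4.1, outside an event of probability $e^{-c\sqrt L}$ we have $N(\Lambda_{L/2},f(0)-CL^2)\ge L$. Start from $r=L/2$ and $\varphi=L^{1-d}$, and apply (4.2) until $\varphi>\varepsilon_0$.

For small $\varepsilon_0$, the quantity $\varphi^\alpha$ at least doubles at each step. So there are at most $C\log L$ steps, and $r$ increases in total by at most $2\varepsilon_0^\alpha L+C\log L\le L/4$. The level decreases by at most $CL^2\log L\le L^3$. The failure probabilities sum to at most $\exp(-L^{1/5})$. ∎

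## 5. The optimal threshold

Lemma 4.2 lowers the level by $CL^2/K$. To lose only $CL$, we need heavy blocks whose size is comparable to $L$ and whose density does not deteriorate from one scale to the next. We obtain them by showing that sharp drops of $f$ are rare.

### 5.1. A surface bound

Put $A=16d$. Let $K\le R$ be dyadic, let $\rho>0$, and put $\beta=20C_1R^2/K$.

**Definition 5.1.** A $K$-block $B$ is a *cliff at level $t$* if both of the following hold.

- $N(B,t+\beta)\ge\rho K^d$.
- For some $i$ and some integer $m$ with $0<|m|\le A$, we have $f<t$ at all sites within distance $1$ of $B+mK\mathbf e_i$.

**Lemma 5.1.** *Assume $K\ge C_\rho$ and $100dK\le R\le K^4$. With probability at least $1-\exp(-R^{d-1})$, the following holds for every solution in $\Lambda_{4R}$ and every $t$. The box $\Lambda_{2R}$ contains at most $C_\rho(R/K)^{d-1}$ cliffs at level $t$.*

*Proof.* Let $\Theta\ge2$ be an integer, and put $p=\Theta(R/K)^{d-1}$. Suppose that there are at least $2d(A+1)^dp$ cliffs. We can select $p$ of them with the same $i$ and the same sign of $m$, whose corners are at mutual distance more than $AK$.

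In each selected block $B$, take a slice $\Sigma$ with $N(\Sigma,t+\beta)\ge2\rho K^{d-1}$ and declare it free. Pin one slice of the corresponding block $B+mK\mathbf e_i$. The separation ensures that this is a configuration.

We apply Proposition 3.3 with $r=4R$. Since $f<t$ on the shifted pinned slices, we may take
$$D=\#\partial\Lambda_{4R},\qquad W=C\Theta R^{d-1},\qquad J=2\rho\Theta R^{d-1}.$$
Here $D$ is comparable to $R^{d-1}$. There are at most $R^{Cp}$ configurations. The total probability is therefore at most
$$\exp\Big(R^{d-1}\big[C\log\Theta+C\Theta K^{1-d}\log K-2c_1\rho\Theta\big]\Big).$$
The bracket is at most $-1$ when $\Theta$ and $K$ are large in terms of $\rho$. ∎

### 5.2. Descent through scales

We choose, in this order, a small $\varepsilon\le\varepsilon_0$, a large dyadic number $n$, and a large dyadic number $L_1$. All three depend only on $d,M,\sigma$. Set
$$C_*=L_1^3,\qquad c_*=L_1^{-5/6},\qquad w(K)=\max(K^{1/6},c_*K).$$
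Thus $w(K)=K^{1/6}$ for $K\le L_1$, and $w(K)=c_*K$ for $K\ge L_1$. In the rest of this section, $c$ and $C$ do not depend on $\varepsilon,n,L_1$.

**Definition 5.2.** A site $x$ is *$K$-good* if every solution in $\Lambda_K(x)$ satisfies
$$N\big(\Lambda_K(x),\ f(x)-C_*K\big)\ge\varepsilon(K/2)^d .$$

**Theorem 5.2.** *For every dyadic $K\ge L_1^{1/4}$ and every $x\in\mathbb L$,*
$$\mathbb P(x\text{ is not }K\text{-good})\le e^{-w(K)}.\tag{5.1}$$

The proof is by induction on the scale. Its main step is the following lemma.

**Lemma 5.3.** *Let $L>L_1$ be dyadic. Assume (5.1) for all $x$ and all dyadic $K\in[L^{1/4},L/n]$. Then, with probability at least $1-e^{-48c_*L}$, all solutions in $\Lambda_L$ and all $t$ satisfy*
$$N(\Lambda_{L/2},t)\ge\varepsilon(L/2)^d\ \Longrightarrow\ N\big(\Lambda_L,\ t-C_*L/4\big)\ge\varepsilon L^d.$$

*Proof.* Let $K_0$ be the smallest dyadic number that is at least $L^{1/4}$, and let $K_1=L/n$.

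For dyadic $K\in[K_0,K_1]$, put $\eta_K=(K/L)^{1/4}$, and let $R$ be the largest dyadic number not exceeding $K/\eta_K$. We use cliffs with $\rho=6^{-d}\varepsilon$. The corresponding gap is $\beta_K=20C_1R^2/K\le C\sqrt{KL}$. Lemma 5.1 applies when $n$ and $L_1$ are large.

**(Step 1: exceptional sites.)** Tile $\Lambda_{L/2}$ by boxes $\Lambda_R(z)$. Each $z$ lies in $R\mathbb Z^d$, and $\Lambda_{4R}(z)\subset\Lambda_L$. Call $x\in\Lambda_{L/2}$ *$K$-exceptional* if one of the following occurs.

(a) Some site within distance $AK$ of $x$ is not $K$-good.

(b) The conclusion of Lemma 5.1 fails around the center of the tile containing $x$.

Event (a) depends on the potential within distance $CK$ of $x$, and it has probability at most $CK^de^{-w(K)}\le e^{-w(K)/2}$. Event (b) depends on the potential within distance $5R$ of $x$, and it has probability at most $e^{-R}$.

By Lemma A.2, there are at most $2\eta_KL^d$ $K$-exceptional sites, outside an event of probability at most
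$$e^{-c\eta_K(L/K)^2w(K)}+e^{-c\eta_K(L/R)^2R}\le e^{-cn^{3/4}c_*L}+e^{-cL}.\tag{5.2}$$

In the same way, outside an event of probability $e^{-L}$, at most $n^{-1/4}L^d$ sites of $\Lambda_{L/2}$ lie within distance $4dK_0$ of a site where the conclusion of Proposition 4.3 fails at scale $K_0$. Here we used $(L/K_0)^2\ge L^{3/2}/4$. We work outside all these events.

**(Step 2: passing to the next smaller scale.)** For a solution in $\Lambda_L$, let
$$X(K,s)=\{x\in\Lambda_{L/2}:\ f(y)\ge s\text{ for some }y\text{ with }|y-x|\le4dK\}.$$
We claim that, for every $s$,
$$\#\Big(X(2K,s)\setminus X\big(K,\ s-d(C_*K+\beta_K)\big)\Big)\le C_\varepsilon\eta_KL^d.\tag{5.3}$$

Put $s_j=s-j(C_*K+\beta_K)$. Discard the $K$-exceptional sites. Also discard the sites within distance $AK$ of a cliff at one of the levels $s_1,\dots,s_d$. In a tile where (b) does not occur, the latter number at most $C_\varepsilon KR^{d-1}$. So we have discarded at most $C_\varepsilon\eta_KL^d$ sites in all.

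Let $x\in X(2K,s)$ be a remaining site. Choose $y^0$ with $|y^0-x|\le8dK$ and $f(y^0)\ge s_0$. We move this site toward $x$, one coordinate at a time.

Suppose that $f(y^{j-1})\ge s_{j-1}$. Since $y^{j-1}$ is $K$-good, some $K$-block $B$ meeting $\Lambda_K(y^{j-1})$ has
$$N(B,s_j+\beta_K)\ge6^{-d}\varepsilon K^d .$$
Let $B'$ be the block in the same column of direction $j$ whose range of $j$-th coordinates contains $x_j$. Either $B'=B$, or we use that $B$ is not a cliff at level $s_j$. In both cases there is a site $y^j$ within distance $1$ of $B'$ with $f(y^j)\ge s_j$. It satisfies
$$|y^j_j-x_j|\le K,\qquad |y^j_l-y^{j-1}_l|\le3K\quad(l\ne j).$$
All the sites $y^j$ and blocks $B$ lie within distance $12dK$ of $x$, and $B'$ is a translate of $B$ by at most $AK$. So the uses of goodness and of Definition 5.1 are justified. At the end we have $|y^d-x|\le3dK$, which proves (5.3).

**(Step 3: heavy macroscopic blocks.)** Suppose that $N(\Lambda_{L/2},t)\ge\varepsilon(L/2)^d$. Apply (5.3) for $K=K_1,K_1/2,\dots,K_0$, and then apply Proposition 4.3 at scale $K_0$. Note that $\sum_K\eta_K\le Cn^{-1/4}$.

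We obtain a set $Y$ with $\#Y\le C_\varepsilon n^{-1/4}L^d$ such that
$$N\big(\Lambda_{AK_0}(x),\ t'\big)\ge\varepsilon_0K_0^d\qquad\text{for all }x\in X(2K_1,t)\setminus Y,\tag{5.4}$$
where
$$t'=t-\sum_Kd(C_*K+\beta_K)-K_0^3\ \ge\ t-\frac{2dC_*L}n-CL .$$
We take $n$ so large that $\#Y\le\frac18\varepsilon(L/2)^d$.

Let $U$ be the union of the $K_1$-blocks in $\Lambda_{L/2}$ that contain a site with $f\ge t$. Then $U\subset X(2K_1,t)$ and $\#U\ge\varepsilon(L/2)^d\ge8\#Y$. So at least half of the blocks of $U$ have at most a quarter of their sites in $Y$.

Let $B$ be such a block. Since $K_0/K_1$ is small, at least half of the sites $x\in B$ satisfy both $x\notin Y$ and $\Lambda_{AK_0}(x)\subset B$. Summing (5.4) over these sites counts each site of $B$ at most $CK_0^d$ times. Hence
$$N(B,t')\ge c\,\varepsilon_0K_1^d .$$
There are at least $c\varepsil(2L/K_1)^d$ such blocks. Their density $c\varepsilon_0$ does not depend on $\varepsilon$, and this is what closes the induction.

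**(Step 4: growth.)** Apply Lemma 4.2 with $K=K_1$, with density $c\varepsilon_0$, and with $\psi=c\varepsilon$. The conditions (4.1) hold when $L_1$ is large. Sum over the $L/4$ disjoint shells $\partial\Lambda_r$ with even $r\in(L/2,L]$. Outside an event of probability $\exp(-c\varepsilon^\gamma L)$, we get
$$N\big(\Lambda_L,\ t'-2C_1nL\big)\ge\frac{c\,\varepsilon^\gamma}{\log(1/\varepsilon)}L^d\ge\varepsilon L^d .$$
The last inequality holds for small $\varepsilon$ because $\gamma<1$, and it fixes $\varepsilon$.

The level has decreased by at most $(2dC_*/n+Cn)L$. This is at most $C_*L/4$ if $n\ge16d$ and $L_1$ is large.

Finally, we take $n$ so large that $cn^{3/4}\ge100$ in (5.2). There are at most $C\log L$ scales, $c_*L\ge L^{1/6}$, and $c_*\to0$ as $L_1\to\infty$. Hence the failure probabilities sum to at most $e^{-48c_*L}$ for large $L_1$. ∎

### 5.3. Proof of Theorem 5.2

For $K\le L_1$, the bound (5.1) follows from Proposition 4.3. Let $L>L_1$ be dyadic, and assume (5.1) at all smaller dyadic scales $K\ge L_1^{1/4}$. We prove (5.1) at scale $L$, taking $x=0$ for simplicity.

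Let $G(x,L_1)$ be the event of Proposition 4.3 in $\Lambda_{L_1}(x)$. For dyadic $\ell\in(L_1,L/2]$, let $G(x,\ell)$ be the event that the implication in Lemma 5.3 holds in $\Lambda_\ell(x)$. Each $G(x,\ell)$ depends only on the potential in $\Lambda_\ell(x)$. It fails with probability at most $e^{-48c_*\ell}$.

Call $x$ *regular* if $G(x,\ell)$ holds for all dyadic $\ell\in[L_1,L/2]$. At a regular site, every solution in $\Lambda_{L/2}(x)$ satisfies
$$N\big(\Lambda_{L/2}(x),\ f(x)-L_1^3-C_*L/4\big)\ge\varepsilon(L/2)^d.\tag{5.5}$$

Given a solution in $\Lambda_L$, follow its chain from $0$ until it first reaches distance $L/4$. Every site $x$ visited satisfies $f(x)\ge f(0)-dL$ and $\Lambda_{L/2}(x)\subset\Lambda_L$. If one of these sites is regular, then (5.5) gives the inequality in Definition 5.2.

Hence, if $0$ is not $L$-good, there is a path of irregular sites from $0$ to distance $L/4$ with steps of length at most $2$. Assign to each site $x$ of this path a scale $\ell(x)$ at which $G(x,\ell(x))$ fails.

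Go through the sites in decreasing order of $\ell(x)$. Keep $x$ if $|x-x'|\ge\ell(x)+\ell(x')$ for every $x'$ already kept. The kept boxes are disjoint, and every site of the path is within distance $2\ell(x')$ of a kept site $x'$.

Following the path and erasing loops, we obtain disjoint boxes $\Lambda_{\ell_1}(x^1),\dots,\Lambda_{\ell_k}(x^k)$ for which the events $G(x^j,\ell_j)$ all fail, and
$$|x^1|\le2\ell_1,\qquad |x^{j+1}-x^j|\le3(\ell_j+\ell_{j+1}),\qquad |x^k|\ge L/4-2\ell_k .$$
In particular, $\sum_j\ell_j\ge L/24$. For given scales, there are at most $\prod_j\ell_j^{3d}$ choices of the centers. By independence,
$$\mathbb P(0\text{ is not }L\text{-good})\le e^{-c_*L}\sum_{k\ge1}\Big(\sum_{\ell\ge L_1}\ell^{3d}e^{-24c_*\ell}\Big)^k .$$
Since $c_*\ell\ge\ell^{1/6}$ for $\ell\ge L_1$, the inner sum is at most $1/2$ when $L_1$ is large. This proves (5.1) at scale $L$. ∎

## 6. Proof of the main theorems

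We return to the original coordinates and write $Q_L(x)=x+Q_L$.

### 6.1. Proof of Theorem 1.1

Let $K$ be the largest dyadic number not exceeding $L/2$. For $x\in Q_{L/2}$, Lemma 2.1 gives $\Phi^{-1}\Lambda_K(\Phi x)\subset Q_L$. By Theorem 5.2, all the sites $\Phi x$ with $x\in Q_{L/2}$ are $K$-good, outside an event of probability $CL^de^{-c_*K}\le e^{-cL}$.

Apply Definition 5.2 at a site where $|u|$ attains its maximum over $Q_{L/2}$, and use $\Gamma(E)\le(2+|E|)^C$. ∎

### 6.2. Proof of Theorem 1.2

By the Borel–Cantelli lemma, almost surely there is $\ell_0$ such that the conclusion of Theorem 1.1 holds in $Q_\ell(x)$ for all integers $\ell\ge\ell_0$ and all $|x|\le\ell^2$.

(1) For large $L$ we have $\|u\|_{\ell^\infty(Q_{L/2})}\ge2^{-L}$. Hence $cL^d$ sites of $Q_L$ satisfy $|u|\ge(2+|E|)^{-CL}$. At least half of them have $|x|\ge c'L$, and the assertion follows.

(2) Let $S$ be the exceptional set, and take a small $\eta'>\eta$. For large $|x|$, put $\ell=\lceil C(\eta')^{1/d}|x|\rceil\le|x|$. Then $Q_\ell(x)\subset Q_{2|x|}$ contains at most $\eta'(5|x|)^d$ sites of $S$. If $C$ is large, this is less than the number $c\ell^d$ in Theorem 1.1.

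So one of the sites given by that theorem lies outside $S$. It follows that, for all large $|x|$,
$$|u(x)|\le e^{\mu|x|/2},\qquad\text{where }e^\mu=(2+|E|)^{C(\eta')^{1/d}} .$$
The function $v(x)=e^{-\mu|x|}u(x)$ is then a nonzero element of $\ell^2$, and
$$(H-E)v(x)=\sum_{|y-x|_1=1}\big(e^{\mu(|y|-|x|)}-1\big)v(y).$$
Since $H$ is self-adjoint, $\operatorname{dist}(E,\operatorname{Spec}H)\le2d(e^\mu-1)$.

When $C(\eta')^{1/d}\le1/2$, this first gives $|E|\le C$, and then $\operatorname{dist}(E,\operatorname{Spec}H)\le C(\eta')^{1/d}$. Now let $\eta'\downarrow\eta$. ∎

### 6.3. Proof of Theorem 1.3

We work on the almost sure event of Section 6.2. Fix $x$ and $Z$. Choose $L\ge\max(\ell_0,2|x|)$ such that $\#(Q_L\setminus Z)$ is less than the number $cL^d$ in Theorem 1.1. Put $Z_L=Z\cap Q_L$. Every solution in $Q_L$, at every $E\in\mathbb C$, satisfies
$$|u(x)|\le(2+|E|)^{CL}\|u\|_{\ell^\infty(Z_L)}.\tag{6.1}$$

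Let $\overline Q$ consist of $Q_L$ and its neighbors. By recursion in the first coordinate, any function $u$ on $\overline Q$ is a linear function of
$$\theta=u|_{\overline Q\setminus(Q_L+\mathbf e_1)}\qquad\text{and}\qquad\big((H-E)u\big)\big|_{Q_L},$$
with coefficients polynomial in $E$. Both sets of data can be prescribed freely.

For solutions, write $u(x)=b(E)\theta$ and $u|_{Z_L}=F(E)\theta$. Let $F=U_1SU_2$ be the Smith normal form over $\mathbb C[E]$. Let $s_j$ be the diagonal entries of $S$, with $s_j=0$ beyond the rank.

Taking $\theta$ to be the $j$-th column of $U_2^{-1}$ in (6.1) gives
$$|(bU_2^{-1})_j(E)|\le C(E)\,|s_j(E)|,$$
where $C(E)$ is locally bounded on $\mathbb C$. Hence $s_j$ divides $(bU_2^{-1})_j$ for every $j$. It follows that $b=pF$ for some row $p=(p_y)_{y\in Z_L}$ of polynomials.

Thus, for an arbitrary function $u$, the quantity $u(x)-\sum_yp_y(E)u(y)$ depends only on $((H-E)u)|_{Q_L}$. As $H$ is symmetric, this means that
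$$\delta_x-\sum_{y\in Z_L}p_y(E)\delta_y=(H-E)v(E)$$
for a polynomial $v(E)$ whose coefficients are supported in $Q_L$. The linear map $\sum_kE^kv_k\mapsto\sum_kH^kv_k$ sends the right side to zero. Therefore
$$\delta_x=\sum_{y\in Z_L}p_y(H)\delta_y .$$

If $i\partial_t\psi=H\psi$ and $\psi=0$ on $(0,1)\times Z$, this identity gives
$$\psi(t,x)=\sum_{y\in Z_L}p_y(i\partial_t)\psi(t,y)=0 .$$
This completes the proof. ∎

## Appendix A. Some useful lemmas

**Lemma A.1.** *The following facts are standard.*

1. *(Loomis–Whitney [LW49].) Every finite $S\subset\mathbb Z^d$ has a projection along some coordinate direction with at least $(\#S)^{1-1/d}$ elements.*
2. *([War68, PR93].) A family of $m\ge1$ real polynomials of degree at most $k\ge1$ in two variables has at most $(Cmk)^2$ sign vectors in $\{-,0,+\}^m$.*
3. *([Sch86, Theorem 8.4].) A nonempty polyhedron $\{\theta:F\theta\le b\}$ contains a nonempty affine subspace $\{\theta:F'\theta=b'\}$, where $F'\theta\le b'$ is a subsystem. The rows of $F'$ may be taken linearly independent.*

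The next lemma uses the coloring argument of [Jan04].

**Lemma A.2.** *Let $K\le L$ be positive integers, and let $0<\eta\le1$. For $x\in\Lambda_L$, let $\mathcal E_x$ be an event that depends only on the potential in $\Lambda_K(x)$. If $\mathbb P(\mathcal E_x)\le p\le c\eta^2$ for all $x$, then*
$$\mathbb P\Big(\sum_{x\in\Lambda_L}\mathbf 1_{\mathcal E_x}\ge\eta L^d\Big)\le p^{\,c\eta(L/K)^d}.$$

*Proof.* Split the sites into $(2K)^d$ residue classes modulo $2K$. Each class has at most $(2L/K)^d$ sites, and the events within a class are independent. Put $\lambda=\frac12\log(1/p)\ge1$. By convexity,
$$\mathbb E\exp\Big(\frac\lambda{(2K)^d}\sum_x\mathbf 1_{\mathcal E_x}\Big)\le\exp\big((2L/K)^d\sqrt p\big).$$
Markov's inequality bounds the probability by $\exp\big((L/K)^d(2^d\sqrt p-2^{-d}\lambda\eta)\big)$. This proves the lemma when $\sqrt p\le4^{-d}\eta/2$. ∎

## References

[BK05] J. Bourgain and C. E. Kenig. On localization in the continuous Anderson–Bernoulli model in higher dimension. *Invent. Math.* 161 (2005), 389–426.

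[BLMS22] L. Buhovsky, A. Logunov, E. Malinnikova and M. Sodin. A discrete harmonic function bounded on a large portion of $\mathbb Z^2$ is constant. *Duke Math. J.* 171 (2022), 1349–1378.

[DS20] J. Ding and C. K. Smart. Localization near the edge for the Anderson Bernoulli model on the two dimensional lattice. *Invent. Math.* 219 (2020), 467–506.

[Jan04] S. Janson. Large deviations for sums of partly dependent random variables. *Random Structures Algorithms* 24 (2004), 234–248.

[Jit07] S. Jitomirskaya. Ergodic Schrödinger operators (on one foot). *Proc. Sympos. Pure Math.* 76 (2007), 613–647.

[Li22] L. Li. Anderson–Bernoulli localization at large disorder on the 2D lattice. *Comm. Math. Phys.* 393 (2022), 151–214.

[Li26] L. Li. On support cardinality for the discrete Schrödinger equation. arXiv:2606.26149, 2026.

[LLZ26] L. Li, S. Liu and L. Zhang. Localization near the edge for the lattice Anderson–Bernoulli model in general dimension. arXiv:2609.30209, 2026.

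[LSZ26a] S. Liu, Y. Shi and Z. Zhang. Anderson localization for the hierarchical Anderson–Bernoulli model on $\mathbb Z^d$. arXiv:2604.18989, 2026.

[LSZ26b] S. Liu, Y. Shi and Z. Zhang. Quantitative unique continuation on simplex and $\mathbb Z^n$. arXiv:2608.11602, 2026.

[LW49] L. H. Loomis and H. Whitney. An inequality related to the isoperimetric inequality. *Bull. Amer. Math. Soc.* 55 (1949), 961–962.

[LZ22] L. Li and L. Zhang. Anderson–Bernoulli localization on the three-dimensional lattice and discrete unique continuation principle. *Duke Math. J.* 171 (2022), 327–415.

[PR93] R. Pollack and M.-F. Roy. On the number of cells defined by a set of polynomials. *C. R. Acad. Sci. Paris Sér. I Math.* 316 (1993), 573–577.

[Sch86] A. Schrijver. *Theory of Linear and Integer Programming.* Wiley, 1986.

[VC71] V. N. Vapnik and A. Ya. Chervonenkis. On the uniform convergence of relative frequencies of events to their probabilities. *Theory Probab. Appl.* 16 (1971), 264–280.

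[War68] H. E. Warren. Lower bounds for approximation by nonlinear manifolds. *Trans. Amer. Math. Soc.* 133 (1968), 167–178.
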